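\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,titlesec,hyperref}

\titleformat{\section}[block]{\scshape\filcenter\Large}{\thesection.}{.5em}{}
\titleformat{\subsection}[block]{\bfseries\filcenter\large}{\thesubsection.}{.5em}{}
\titleformat{\subsubsection}[runin]{\bfseries}{\thesubsubsection.}{.5em}{}[.]
\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newcommand{\nf}{\operatorname{nf}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\GG}{\mathbf{G}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\scshape Convergent presentations\\[4pt] and commensurated subgroups}

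\bigskip
\begin{minipage}{14cm}\small
\textbf{Abstract --}
A group has a finite convergent presentation when a normal subgroup and the corresponding quotient have one. This article proves two such extension theorems for subgroups that are only commensurated. A group inherits a finite convergent presentation from a stabilizer whenever it acts cocompactly on a finite product of locally finite hyperbolic graphs, or chamber-transitively on a locally finite building. It follows that finite convergence holds throughout the quasi-isometry class of a product of non-elementary hyperbolic groups, provided that at most one factor is quasi-isometric to a symmetric space. It also holds for the $S$-arithmetic subgroups of anisotropic simply connected simple groups of real rank one.

\smallskip
\textbf{M.S.C. 2020 -- Primary:} 68Q42, 20F65. \textbf{Secondary:} 20F67, 20E42, 22E40.
\end{minipage}
\end{center}

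{\small\tableofcontents}

\section{Introduction}

A convergent presentation of a group, also called a complete rewriting system, is a set of oriented relations that transforms every word into a unique normal form, in whatever order the relations are applied. A finite convergent presentation solves the word problem and yields a free resolution of finite type~\cite{Brown}. For finitely presented groups, these two consequences are invariant under quasi-isometry. Whether the existence of a finite convergent presentation is itself invariant is an open problem, recorded by Gray and Linton in~\cite{GL}. It is open even for the passage to a subgroup of finite index~\cite{PW}.

This article answers the question positively for products of hyperbolic groups with at most one factor of Lie type. It does not settle the question for arbitrary groups. The answer comes from an extension theorem, which has other applications.

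\subsection*{Finite convergence and extensions}

Groves and Smith proved that finite convergence is preserved by group extensions and by passage to overgroups of finite index~\cite{GS}. Gray and Linton proved a combination theorem for graphs of groups. They deduced that a finite graph of finitely generated free groups has a finite convergent presentation after a free product with a free group of rank at most two~\cite{GL}. Their results cover the locally quasi-convex virtually compact special hyperbolic groups, a case of a problem of Diekert, Duncan and Miasnikov~\cite[Problem~2.6]{DDM}. The free factor arises from the presence of several orbits of vertices, and it is not known whether a free factor can always be removed~\cite{PW}.

A group that is quasi-isometric to a direct product need not be an extension. It may even be simple~\cite{BM}. What remains of the product structure is an action on a product of spaces~\cite{Margolis}. When these spaces are locally finite graphs, a vertex stabilizer $H$ is \emph{commensurated}: its intersection with each of its conjugates has finite index in both. There is a geometry on $G/H$, but there is no quotient group to present.

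\subsection*{Extension along a commensurated subgroup}

Our main result allows any finite number of orbits and needs no free factor.

\begin{quote}
\textbf{Theorem~\ref{T:Products}.}
\emph{Let $G$ act on a finite product of connected locally finite hyperbolic graphs, with finitely many orbits of vertices. If the stabilizer of some vertex has a finite convergent presentation, then so does $G$.}
\end{quote}

\noindent
The second result replaces hyperbolicity with transitivity.

\begin{quote}
\textbf{Theorem~\ref{T:Buildings}.}
\emph{Let $G$ act on a locally finite building of finite rank, preserving types and transitively on chambers. If the stabilizer of a chamber has a finite convergent presentation, then so does $G$.}
\end{quote}

In both cases a normal form is a path in $G/H$ followed by a normal form of $H$. Letters of $H$ are pushed to the right, as in~\cite{GS}. Paths are normalized two letters at a time, as in Garside theory~\cite{DG}.

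\subsection*{Termination by minimal words}

The difficulty in Theorem~\ref{T:Products} is that a geodesic may avoid the orbit $G/H$. We therefore let normal paths make detours through orbit points that cannot be distinguished from the target by nearby distance measurements. Such points exist by the finiteness argument behind Cannon's cone types~\cite{Cannon}. Because of the detours, a rule may lengthen both a word and the path that it describes.

To prove termination, we follow the influence of the last letter of a minimal non-terminating word, in the spirit of Dershowitz's forward closures~\cite{Dershowitz}. We do this three times. The first pass makes the path almost geodesic in every factor. The second separates its initial point from the other points. The third shows that its first letter stabilizes, which contradicts minimality.

\subsection*{Quasi-isometries and arithmetic groups}

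With one factor and a trivial stabilizer, Theorem~\ref{T:Products} applies to every hyperbolic group. These groups can then serve as stabilizers in either theorem.

\begin{quote}
\textbf{Theorem~\ref{T:QI}.}
\emph{Let $\Gamma_1,\dots,\Gamma_m$ be non-elementary hyperbolic groups, at most one of which is quasi-isometric to a rank one symmetric space. Then every finitely generated group quasi-isometric to $\Gamma_1\times\dots\times\Gamma_m$ has a finite convergent presentation.}
\end{quote}

\noindent
This class contains the simple groups of~\cite{BM} and the non-biautomatic group of~\cite{HV}.

\begin{quote}
\textbf{Theorem~\ref{T:Arithmetic}.}
\emph{Let $\GG$ be a simply connected, absolutely almost simple, anisotropic group over a number field $K$, such that $\GG(K\otimes_{\mathbb Q}\mathbb R)$ has real rank one. Then every $S$-arithmetic subgroup of $\GG(K)$ has a finite convergent presentation.}
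\end{quote}

\noindent
The ranks at the finite places are arbitrary.

\subsection*{Organization of the article}

Section~\ref{S:Preliminaries} contains a lemma on infinite rewriting sequences and a lemma on hyperbolic graphs. Section~\ref{S:Heads} describes the presentations used in both extension theorems. These theorems are proved in Sections~\ref{S:Products} and~\ref{S:Buildings}. Section~\ref{S:Applications} gives the applications and identifies the case that remains open.

\section{Preliminaries}
\label{S:Preliminaries}

This section fixes our conventions on rewriting and on hyperbolic graphs. We refer to~\cite{Polygraphs} for the general theory of convergent presentations.

\subsection{Presentations and rewriting sequences}

\subsubsection{Presentations}
A \emph{presentation} $(\Sigma,\Rr)$ consists of an alphabet $\Sigma$ and a set $\Rr$ of rules $\ell\to r$, where $\ell,r\in\Sigma^*$ and $\ell$ is not empty. It presents the quotient of $\Sigma^*$ by the congruence generated by the rules. A \emph{step} has the form $u\ell u'\to uru'$. A \emph{reduct} of a word is obtained from it by zero or more steps. A word is \emph{irreducible} if no step starts from it, and \emph{terminating} if no infinite sequence of steps starts from it. The presentation is \emph{terminating} if all words are. It is \emph{convergent} if moreover any two reducts of a word have a common reduct.

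\subsubsection{Positions}
A word of length $n$ has \emph{positions} $0,\dots,n$, and $0$ is the \emph{initial} one. The \emph{left end} and the \emph{right end} of a step $u\ell u'\to uru'$ are the positions $|u|$ and $|u\ell|$ of its source. The positions strictly inside $\ell$ are \emph{deleted}, and those strictly inside $r$ are \emph{new}. When $r$ is empty, we regard the right end as deleted too. Every other position of the source is identified with the corresponding position of the target.

\subsubsection{Marked positions}
\label{SSS:Marked}
A non-terminating word is \emph{prefix-minimal} if its proper prefixes are terminating. Every non-terminating word has a prefix-minimal prefix.

Let $w_0\to w_1\to\cdots$ be an infinite sequence of steps, with $w_0$ prefix-minimal. We define factorizations $w_n=u_nv_n$, starting with $v_0$ equal to the last letter of $w_0$.
\begin{enumerate}[\bf i)]
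\item If the step $w_n\to w_{n+1}$ takes place inside $u_n$, then $u_{n+1}$ is the word obtained from $u_n$ by this step.
\item Otherwise, $u_{n+1}$ is the shorter of $u_n$ and the prefix of $w_n$ that stops at the left end of the step.
\end{enumerate}
The positions of $w_n$ greater than $|u_n|$ are called \emph{marked}. In $w_0$, only the last position is marked.

\begin{lemma}
\label{L:Marked}
With this notation, the following statements hold.
\begin{enumerate}[\bf i)]
\item A marked position of $w_{n+1}$ is either a marked position of $w_n$, or a new position of a step whose right end is marked in $w_n$.
\item For $m\geq n$, the word $u_m$ is a prefix of a reduct of $u_n$.
\item For $m$ large enough, $u_m$ does not depend on $m$ and $v_m$ is non-terminating.
\end{enumerate}
\end{lemma}

\begin{proof}
A step inside $u_n$ does not change the marked positions. Any other step has a marked right end and deletes the positions between its two ends. This gives \textbf{i)}. Statement \textbf{ii)} follows by induction on $m$.

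By keeping the letters that are cut off, we lift the steps inside the words $u_n$ to a sequence of steps starting from $u_0$. Since $u_0$ is terminating, there are finitely many of them. After the last one, $u_n$ can only be shortened, so it is eventually constant. All later steps take place inside $v_n$. This gives \textbf{iii)}.
\end{proof}

\subsection{Hyperbolic graphs}

\subsubsection{Gromov products}
We identify a connected graph with its set of vertices, equipped with the path metric $d$. We set $(x|y)_v=\frac12(d(v,x)+d(v,y)-d(x,y))$, so that
\begin{equation}
\label{E:Gromov}
0\leq (x|y)_v\leq d(v,x),\qquad (x|y)_v+(x|v)_y=d(v,y),\qquad d(x,y)\geq d(v,y)-(x|y)_v .
\end{equation}
The graph is \emph{hyperbolic} if there is an integer $\delta\geq1$ such that, for all vertices,
\begin{equation}
\label{E:Hyperbolic}
\min\{(x|y)_v,(y|z)_v\}\leq (x|z)_v+\delta .
\end{equation}
In that case, every geodesic from $p$ to $t$ contains a vertex $u$ such that
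\begin{equation}
\label{E:Geodesic}
d(v,u)\leq (p|t)_v+3\delta .
\end{equation}
Indeed, choose $u$ with $d(p,u)=\lfloor (v|t)_p\rfloor$. The numbers $(p|v)_u$ and $(v|t)_u$ differ by at most $1/2$. The smaller one is at most $\delta$, and their sum is $d(v,u)-(p|t)_v$.

\subsubsection{Indistinguishable vertices}
For an integer $\rho\geq1$, we write $t\approx_{v,\rho}t'$ when the function $p\mapsto d(p,t)-d(p,t')$ is constant on the closed ball of centre $v$ and radius $\rho$. This is an equivalence relation. In a locally finite graph it has finitely many classes, since the integers $d(p,t)-d(v,t)$ lie in $[-\rho,\rho]$ for $p$ in the ball.

\begin{lemma}
\label{L:Germs}
Suppose that $t\approx_{v,\rho}t'$ in a hyperbolic graph.
\begin{enumerate}[\bf i)]
\item If $d(v,t)\geq\rho$, then $d(v,t')\geq(t|t')_v\geq\rho$. If $d(v,t)<\rho$, then $t=t'$.
\item If $(p|t)_v\leq\rho-4\delta$, then $d(p,t)-d(p,t')=d(v,t)-d(v,t')$.
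\end{enumerate}
\end{lemma}

\begin{proof}
A vertex of the ball lies on a geodesic from $v$ to $t$ if and only if it lies on a geodesic from $v$ to $t'$. If $d(v,t)\geq\rho$, some vertex at distance $\rho$ from $v$ does so, and $(t|t')_v\geq\rho$ follows. Otherwise $d(v,t')<\rho$ by symmetry. Each of $t$ and $t'$ then lies on a geodesic from $v$ to the other, so they are equal.

For \textbf{ii)} we may assume $t\neq t'$, so that $(t|t')_v\geq\rho$. Inequality~\eqref{E:Hyperbolic} gives $(p|t')_v\leq\rho-3\delta$. By~\eqref{E:Geodesic}, the geodesics from $p$ to $t$ and to $t'$ meet the ball. Hence $d(p,t)$ is the minimum of $d(p,u)+d(u,t)$ for $u$ in the ball, and likewise for $t'$. The equality follows.
\end{proof}

\section{Presentations defined by head maps}
\label{S:Heads}

In this section we construct a presentation from a rule that selects the first step of a path in a coset space. Let $G$ act transitively on a set $Y$, let $o\in Y$, and let $H$ be the stabilizer of $o$. We assume that $H$ has a finite convergent presentation $(B,\Rr_H)$.

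\subsection{Head maps and normal forms}

\subsubsection{Head maps}
Let $N$ be a finite $H$-invariant subset of $Y\setminus\{o\}$. For every $y\in N$ choose $a_y\in G$ with $a_yo=y$, and set $A=\{a_y\mid y\in N\}$. A \emph{head map} is a map $T:Y\setminus\{o\}\to N$ satisfying the following conditions.
\begin{enumerate}
\item[\textbf{(H1)}] $T(y)=y$ for every $y\in N$.
\item[\textbf{(H2)}] There is a function $\nu:Y\to\mathbb N$ such that $\nu(a_{T(t)}^{-1}t)<\nu(t)$ for every $t\neq o$.
\item[\textbf{(H3)}] Let $a\in A$ and $t\neq o$. If $aT(t)\neq o$ and $T(aT(t))=ao$, then $at\neq o$ and $T(at)=ao$.
\end{enumerate}
We do not require $T$ to be $H$-equivariant.

\subsubsection{Normal forms}
For $g\in G$ we define a word $\nf(g)$ on $A\sqcup B$ that represents $g$. If $g\in H$, it is the $\Rr_H$-irreducible word representing $g$. Otherwise,
\[
\nf(g)=a\,\nf(a^{-1}g),\qquad\text{where } a=a_{T(go)} .
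\]
The recursion stops by \textbf{(H2)}. By \textbf{(H1)} we have $\nf(a)=a$ for $a\in A$. Hence, for $a,a'\in A$,
\begin{equation}
\label{E:NormalPair}
\nf(aa')=aa'\quad\Longleftrightarrow\quad aa'o\neq o\ \text{ and }\ T(aa'o)=ao .
\end{equation}

\subsection{The associated presentation}

\subsubsection{The rules}
We denote by $P_T$ the finite presentation with alphabet $A\sqcup B$, whose rules are those of $\Rr_H$ together with
\[
ba\to\nf(ba)\quad(b\in B,\ a\in A),
\qquad
aa'\to\nf(aa')\quad(a,a'\in A,\ \nf(aa')\neq aa').
\]
Since $N$ is $H$-invariant, $\nf(ba)$ consists of the letter $a_{bao}$ followed by a word on $B$.

\begin{proposition}
\label{P:Criterion}
If $P_T$ is terminating, then it is a finite convergent presentation of $G$.
\end{proposition}

\begin{proof}
An irreducible word has the form $a_1\cdots a_nu$, with $a_j\in A$ and $u$ an irreducible word on $B$. Set $t_j=a_j\cdots a_no$. We show by descending induction that $t_j\neq o$ and $T(t_j)=a_jo$. For $j=n$ this is \textbf{(H1)}. For $j<n$ we have $a_jT(t_{j+1})=a_ja_{j+1}o$, so the claim follows from~\eqref{E:NormalPair} and \textbf{(H3)}. Thus an irreducible word representing $g$ is equal to $\nf(g)$.

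All the rules hold in $G$. By termination, every word representing $g$ therefore has $\nf(g)$ as a reduct. Hence $P_T$ is convergent and presents $G$.
\end{proof}

\section{Products of hyperbolic graphs}
\label{S:Products}

This section proves the main theorem. Let $X_1,\dots,X_k$ be connected locally finite graphs that satisfy~\eqref{E:Hyperbolic} with the same $\delta$. By an action of $G$ on $X=X_1\times\dots\times X_k$ we mean an action induced by graph automorphisms of $X_1\sqcup\dots\sqcup X_k$. In particular, $G$ may permute the factors. We assume that $X$ has finitely many $G$-orbits.

We fix $o\in X$ and set $Y=Go$. We assume that the stabilizer $H$ of $o$ has a finite convergent presentation $(B,\Rr_H)$. The coordinates of $x\in X$ are written $x_i$.

\subsection{Relays}

\begin{lemma}
\label{L:Existence}
There is an integer $C\geq\delta$ with the following property. Let $R\geq1$ be an integer, let $t\in Y$, and let $I$ be a set of indices such that $d(o_i,t_i)\geq R$ for $i\in I$. Then there is $y\in Y$ such that
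\[
y_i=t_i\quad(i\notin I),\qquad\qquad
y_i\approx_{o_i,R}t_i\ \text{ and }\ d(o_i,y_i)\leq R+C\quad(i\in I).
\]
\end{lemma}

\begin{proof}
For $x\in X$, the relations $\approx_{x_i,6\delta}$ divide $Y$ into finitely many classes. Since $X$ has finitely many orbits and $Y$ is invariant, there is $C\geq\delta$ such that, for every $x$, each of these classes contains a point $y$ with $d(x_i,y_i)\leq C$ for all $i$.

Set $x_i=t_i$ for $i\notin I$. For $i\in I$, let $x_i$ be the vertex at distance $R$ from $o_i$ on a geodesic to $t_i$. Choose $y$ as above in the class of $t$. For $i\notin I$, Lemma~\ref{L:Germs}~\textbf{i)} gives $y_i=t_i$.

Let $i\in I$. Clearly $d(o_i,y_i)\leq R+C$. If $d(o_i,p)\leq R$, then $(o_i|p)_{x_i}\geq d(x_i,p)/2$. Since $(o_i|t_i)_{x_i}=0$, inequality~\eqref{E:Hyperbolic} gives $(p|t_i)_{x_i}\leq\delta$ or $d(x_i,p)\leq2\delta$. In both cases $(p|t_i)_{x_i}\leq2\delta$. Lemma~\ref{L:Germs}~\textbf{ii)} then gives $y_i\approx_{o_i,R}t_i$.
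\end{proof}

\subsubsection{Definition of relays}
The constant $C$ does not depend on $R$. We now fix
\[
\kappa=7C,\qquad R=100C,\qquad L=R+8C .
\]
For vertices $v,y,h$ of one factor, we say that $y$ is a \emph{relay from $v$ to $h$} if
\[
d(v,h)\geq L,\qquad y\approx_{v,R}h,\qquad d(v,y)\leq R+C .
\]
Lemma~\ref{L:Germs}~\textbf{i)} then gives $(y|h)_v\geq R$. Together with~\eqref{E:Gromov} and the triangle inequality, this yields
\begin{equation}
\label{E:Relay}
d(v,y)\geq R,\qquad d(y,h)\geq7C,\qquad (v|h)_y\leq C .
\end{equation}

\begin{lemma}
\label{L:Convexity}
Let $y$ be a relay from $v$ to $h$. For all vertices $p,q$ of the same factor,
\begin{align*}
d(p,y)&<\max\{d(p,v),\ d(p,h)\},\\
d(p,y)+d(y,q)&<\max\{d(p,q)+\kappa,\ d(p,v)+d(v,q),\ d(p,h)+d(h,q)\}.
\end{align*}
\end{lemma}

\begin{proof}
By~\eqref{E:Hyperbolic} and~\eqref{E:Relay}, some $x\in\{v,h\}$ satisfies $(x|p)_y\leq2C$. Since $d(x,y)\geq7C$, we get $d(p,x)\geq d(p,y)+3C$. This is the first inequality.

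If $(p|q)_y\leq3C$, then $d(p,y)+d(y,q)\leq d(p,q)+6C$. Otherwise~\eqref{E:Hyperbolic} gives $(x|q)_y\leq3C$, so that $d(q,x)\geq d(q,y)+C$. The second inequality follows in both cases.
\end{proof}

\begin{lemma}
\label{L:Transport}
Let $s,v,y,h$ be vertices of one factor such that
\[
y\approx_{v,R}h,\qquad (s|h)_v\leq2\kappa,\qquad d(s,v)\geq R-4\kappa .
\]
Then $y\approx_{s,L}h$.
\end{lemma}

\begin{proof}
Let $d(s,p)\leq L$. By~\eqref{E:Hyperbolic}, one of $(p|h)_v$ and $(s|p)_v$ is at most $15C$. In the second case,
\[
(p|h)_v\leq d(v,p)=2(s|p)_v+d(s,p)-d(s,v)\leq30C+8C+28C .
\]
In both cases $(p|h)_v\leq66C\leq R-4\delta$, and Lemma~\ref{L:Germs}~\textbf{ii)} applies.
\end{proof}

\subsubsection{Construction of the head map}
Two points $t,t'\in Y$ have the same \emph{type} if $t_i\approx_{o_i,L}t'_i$ for every $i$. By Lemma~\ref{L:Germs}~\textbf{i)}, the type of $t$ determines the set $I=\{i\mid d(o_i,t_i)\geq L\}$ and the coordinates $t_i$ for $i\notin I$. In particular, $o$ is the only point of its type.

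For every other type, apply Lemma~\ref{L:Existence} to one representative and to this set $I$. Let $T$ send all points of the type to the resulting point $y$. Then $T(t)$ depends only on the type of $t$. As $R\leq L$, for every $t\neq o$ and every $i$,
\begin{equation}
\label{E:Head}
T(t)_i=t_i\qquad\text{or}\qquad T(t)_i\text{ is a relay from $o_i$ to $t_i$.}
\end{equation}
The map $T$ takes its values in the finite $H$-invariant set
\[
N=\{y\in Y\setminus\{o\}\mid d(o_i,y_i)<L\text{ for all }i\}.
\]
We choose the elements $a_y$ arbitrarily.

\begin{proposition}
\label{P:Head}
The map $T$ is a head map.
\end{proposition}

\begin{proof}
For $t\in N$ the set $I$ is empty, which gives \textbf{(H1)}. By~\eqref{E:Relay}, a relay $y$ from $v$ to $h$ satisfies $d(y,h)\leq d(v,h)-R+2C$. So \textbf{(H2)} holds with $\nu(t)=\sum_id(o_i,t_i)$.

For \textbf{(H3)}, set $v=ao$, $y=aT(t)$ and $h=at$, and assume that $y\neq o$ and $T(y)=v$. It suffices to show that $y$ and $h$ have the same type. Let $i$ be such that $y_i\neq h_i$. Translating~\eqref{E:Head} by $a$ shows that $y_i$ is a relay from $v_i$ to $h_i$. In particular $h_i\approx_{v_i,R}y_i$ and $v_i\neq y_i$. Since $v=T(y)$, the vertex $v_i$ is a relay from $o_i$ to $y_i$. Thus $(o_i|y_i)_{v_i}\leq C$ and $d(o_i,v_i)\geq R$. Lemma~\ref{L:Transport} gives $h_i\approx_{o_i,L}y_i$.
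\end{proof}

\subsection{The coarse length of a word}

\subsubsection{Points of a word}
We consider a word $x_1\cdots x_n$ on $A\sqcup B$ together with a base element $g\in G$. The \emph{point} of its position $j$ is $gx_1\cdots x_jo$. Reducts keep the same base. Factors of a word are based so that their positions keep their points. For a position $z$, we write $z_i$ for the $i$-th coordinate of its point. Letters of $A$ change the point, and letters of $B$ do not.

Consider a step of $P_T$ with right end $h$. Let $z$ be a new position and let $v$ be the position just before it. Then, for every $i$,
\begin{equation}
\label{E:New}
z_i=h_i\qquad\text{or}\qquad z_i\text{ is a relay from $v_i$ to $h_i$.}
\end{equation}
If the letter between $v$ and $z$ is in $A$, this follows from~\eqref{E:Head} and the definition of $\nf$. If it is in $B$, then so are the remaining letters of the right-hand side, and $z$ has the same point as $h$.

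\subsubsection{Chains}
A \emph{chain} of a word $w$ is a sequence of positions $p^0<\dots<p^m$, with $m\geq0$. Its \emph{$i$-value} is
\[
\sum_{j=1}^{m}\big(d(p^{j-1}_i,p^j_i)-\kappa\big).
\]
The same formula makes sense when a position is repeated. Merging the two occurrences then raises the value by $\kappa$.

We let $\Lambda_i(w)\in\mathbb N$ be the largest $i$-value of a chain. The \emph{coarse length} of $w$ is $\Lambda(w)=\sum_i\Lambda_i(w)$, and it does not depend on the base. Passing to a factor of $w$ does not increase any $\Lambda_i$.

\begin{lemma}
\label{L:Chains}
Let $w\to w'$ be a step, let $i$ be an index, and let $Q$ be a chain of $w'$ with at least two terms. Then one of the following holds.
\begin{enumerate}[\bf i)]
\item The $i$-value of $Q$ is smaller than $\Lambda_i(w)$.
\item Replacing every new position in $Q$ by the right end of the step gives a chain of $w$ with the same sequence of $i$-th coordinates.
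\end{enumerate}
In particular, $\Lambda_i(w')\leq\Lambda_i(w)$.
\end{lemma}

\begin{proof}
Let $z^0$ be the left end, $z^1<\dots<z^m$ the new positions, and $h$ the right end. We eliminate $z^m,\dots,z^1$ from the chain, in this order. When $z^j$ is treated, the preceding terms lie at or before $z^{j-1}$, and the following terms lie at or after $h$.

If $z^j_i=h_i$, or if $z^j$ is the only term, we replace $z^j$ by $h$. This keeps the value. Otherwise $z^j_i$ is a relay from $z^{j-1}_i$ to $h_i$, by~\eqref{E:New}. Lemma~\ref{L:Convexity} shows that we can raise the value strictly, either by omitting $z^j$ or by replacing it with $z^{j-1}$ or $h$. Here we use its first inequality when $z^j$ is an extremity of the chain, and its second one otherwise. After each replacement we merge repeated positions.

We end with a chain of $w$, and the value has never decreased. If it has increased, then \textbf{i)} holds. If not, no term was omitted or merged and no relay was met, so \textbf{ii)} holds.
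\end{proof}

\subsection{Termination}

\subsubsection{Extremal words}
Suppose from now on, for a contradiction, that $P_T$ is not terminating. We call a word \emph{extremal} if it is non-terminating and has the least coarse length among non-terminating words. By Lemma~\ref{L:Chains}, a non-terminating factor of a reduct of an extremal word is extremal, with the same numbers $\Lambda_i$.

A word is \emph{straight} if, in each of its reducts, all positions $p\leq q\leq p'$ satisfy
\[
(p_i|p'_i)_{q_i}\leq2\kappa\qquad\text{for every }i .
\]
Reducts and factors of straight words are straight.

\begin{lemma}
\label{L:Straight}
There is a straight extremal word.
\end{lemma}

\begin{proof}
Let $w_0$ be a prefix-minimal extremal word, with last point $t$. Choose an infinite sequence of steps from $w_0$ and use the notation of~\ref{SSS:Marked}. Fix $i$. We claim that a chain of $w_n$ has $i$-value smaller than $\Lambda_i(w_0)$ whenever it has at least two terms and contains a marked position $z$ with $z_i\neq t_i$.

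For $n=0$ there is no such chain. For such a chain of $w_{n+1}$, apply Lemma~\ref{L:Chains}. In case \textbf{i)} the claim holds, since $\Lambda_i(w_n)\leq\Lambda_i(w_0)$. In case \textbf{ii)}, Lemma~\ref{L:Marked}~\textbf{i)} shows that the resulting chain of $w_n$ still contains a marked position with coordinate $z_i$. The induction hypothesis applies to it.

Take $m$ large and set $w=v_m$. This word is extremal, with $\Lambda_i(w)=\Lambda_i(w_0)$, and all its non-initial positions are marked. Let $s$ be its first point. Its last point is $t$. If $\Lambda_i(w)>0$, the claim shows that every non-initial position in a chain of maximal $i$-value has coordinate $t_i$. So in all cases
\[
\Lambda_i(w)\leq d(s_i,t_i).
\]
Now let $p\leq q\leq p'$ be positions of a reduct of $w$. The sequence formed by the initial position, $p$, $q$, $p'$ and the last position has $i$-value at least
\[
d(s_i,t_i)+2(p_i|p'_i)_{q_i}-4\kappa .
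\]
This value is at most $\Lambda_i(w)$. Hence $(p_i|p'_i)_{q_i}\leq2\kappa$.
\end{proof}

\subsubsection{Separated words}
A straight word with first point $s$ is \emph{separated} if every index $i$ satisfies one of the following conditions.
\begin{enumerate}[\bf a)]
\item Every non-initial position $z$ satisfies $d(s_i,z_i)\geq R-4\kappa$.
\item All non-initial positions have the same $i$-th coordinate, at distance less than $R-4\kappa$ from $s_i$.
\end{enumerate}
Prefixes of a separated word are separated. So are its reducts, by~\eqref{E:New}. Indeed, in case \textbf{b)} all distances are less than $L$, so no relay is created. In case \textbf{a)}, a new relay $z_i$ from $v_i$ satisfies
\begin{equation}
\label{E:Far}
d(s_i,z_i)\geq d(v_i,z_i)-(s_i|z_i)_{v_i}\geq R-2\kappa ,
\end{equation}
by~\eqref{E:Gromov}, \eqref{E:Relay} and straightness.

\begin{lemma}
\label{L:Separated}
There is a separated extremal word. Every such word begins with a letter of $A$, and its proper suffixes are terminating.
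\end{lemma}

\begin{proof}
By Lemma~\ref{L:Straight}, there is a prefix-minimal straight extremal word $w_0$. Let $t$ be its last point, and apply~\ref{SSS:Marked} again. For $m$ large, $v_m$ is straight and extremal. Let $s$ be its first point.

Suppose that a marked position $z$ of $w_m$ has $z_i\neq t_i$. We trace it back using Lemma~\ref{L:Marked}~\textbf{i)} and~\eqref{E:New}. This gives $n\leq m$ and a marked position $y$ of $w_n$, with predecessor $v$, such that $y_i=z_i$ is a relay from $v_i$. The position $v$ is at least $|u_n|$, and $u_m$ is a prefix of a reduct of $u_n$. So the point $s$ and the points of $v$ and $y$ occur in this order in a reduct of $w_n$. As in~\eqref{E:Far}, we get $d(s_i,z_i)\geq R-2\kappa$. Straightness also gives
\[
d(s_i,t_i)\geq d(s_i,z_i)-(s_i|t_i)_{z_i}\geq R-4\kappa .
\]
Thus $i$ satisfies \textbf{a)} in $v_m$. If there is no such $z$, all non-initial positions of $v_m$ have coordinate $t_i$, and $i$ satisfies \textbf{a)} or \textbf{b)}. Hence $v_m$ is separated.

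Now let $w$ be any separated extremal word. If all indices satisfied \textbf{b)}, all letters after the first would be in $B$. Only rules of $\Rr_H$ could then be applied, and $w$ would be terminating. So some index $i$ satisfies \textbf{a)}. The first letter therefore changes the point, and lies in $A$. Moreover, adding the initial position to a chain of a proper suffix raises its $i$-value by at least $R-5\kappa>0$. Proper suffixes thus have smaller coarse length, and are terminating.
\end{proof}

\begin{theorem}
\label{T:Products}
Let $G$ act on a finite product of connected locally finite hyperbolic graphs, with finitely many orbits of vertices. If the stabilizer of some vertex has a finite convergent presentation, then so does $G$.
\end{theorem}

\begin{proof}
By Propositions~\ref{P:Criterion} and~\ref{P:Head}, it suffices to show that $P_T$ is terminating. If it is not, Lemma~\ref{L:Separated} provides a prefix-minimal separated extremal word $w_0$. We base it at $1$, so that its first point is $o$. Its last point $t$ differs from $o$, since some index satisfies \textbf{a)}.

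Apply~\ref{SSS:Marked} a third time. Every $w_n$ is separated and extremal, so it begins with a letter of $A$. No left-hand side is a single letter of $A$. Hence the right end of every step is at least $2$, and position $1$ is either deleted or remains position $1$.

We claim that the point of every marked position $z\geq2$ of $w_n$ has the type of $t$. This is clear for $n=0$. By Lemma~\ref{L:Marked}~\textbf{i)} and the preceding remark, it suffices to treat a new position $z\geq2$ of a step whose right end $h$ has the type of $t$. Let $v\geq1$ be the predecessor of $z$, and let $i$ be such that $z_i\neq h_i$. Then $z_i$ is a relay from $v_i$ to $h_i$, so $i$ satisfies \textbf{a)}. We thus have
\[
z_i\approx_{v_i,R}h_i,\qquad (o_i|h_i)_{v_i}\leq2\kappa,\qquad d(o_i,v_i)\geq R-4\kappa .
\]
Lemma~\ref{L:Transport} gives $z_i\approx_{o_i,L}h_i$. This proves the claim.

The proper suffixes of the words $w_n$ are terminating. By Lemma~\ref{L:Marked}~\textbf{iii)}, the word $u_n$ is therefore eventually empty, so that all non-initial positions are marked. For the same reason, infinitely many steps have left end $0$. Each of them applies a rule $aa'\to\nf(aa')$. For $n$ large, the claim gives $aa'o\neq o$ and $T(aa'o)=T(t)$.

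After one such step the first letter is $a_{T(t)}$, and it stays so until the next step with left end $0$. At that step $T(aa'o)=T(t)=ao$. By~\eqref{E:NormalPair}, the word $aa'$ is not a left-hand side. This is a contradiction.
\end{proof}

\section{Buildings}
\label{S:Buildings}

This section proves the second extension theorem. Transitivity makes detours unnecessary, and the head map comes from a Garside shadow. Earlier convergent presentations for classes of Coxeter groups, which correspond to thin buildings, are due to Hermiller~\cite{Hermiller}.

\subsection{Garside shadows}

\subsubsection{Projections}
Let $W$ be a Coxeter group of finite rank, with length function $|\cdot|$. A product $xz$ is \emph{reduced} if $|xz|=|x|+|z|$. We then call $x$ a \emph{prefix} and $z$ a \emph{suffix} of $xz$, and write $x\preccurlyeq xz$.

By a theorem of Dehornoy, Dyer and Hohlweg~\cite{DDH,DH}, there is a finite subset $F$ of $W$ that contains the Coxeter generators and is closed under suffixes and under joins of $\preccurlyeq$-bounded subsets. Every $z\in W$ thus has a greatest prefix $\pi(z)$ in $F$. The next lemma is essentially due to Hohlweg, Nadeau and Williams~\cite{HNW}.

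\begin{lemma}
\label{L:Shadow}
If $x\pi(z)$ is reduced, then $xz$ is reduced and $\pi(xz)=\pi(x\pi(z))$.
\end{lemma}

\begin{proof}
First let $x=\sigma$ be a generator. If $\sigma z$ were not reduced, then $\sigma\preccurlyeq z$, hence $\sigma\preccurlyeq\pi(z)$, contrary to the hypothesis. So $\sigma z$ is reduced, and $\pi(\sigma z)=\sigma z'$ with $z'\preccurlyeq z$. The suffix $z'$ lies in $F$, so $z'\preccurlyeq\pi(z)$. Thus $\pi(\sigma z)\preccurlyeq\sigma\pi(z)\preccurlyeq\sigma z$, which gives the equality.

In general, write $x=\sigma x'$ as a reduced product. By induction, $x'z$ is reduced, and $x'z$ and $x'\pi(z)$ have the same projection $e$. The product $\sigma e$ is reduced, because $\sigma\cdot x'\pi(z)$ is. We conclude by applying the first case to $x'z$ and to $x'\pi(z)$.
\end{proof}

\subsection{Chamber-transitive actions}

\subsubsection{Weyl distance}
Let $Y$ be the set of chambers of a building of type $W$, with Weyl distance $d_W$. The building is \emph{locally finite} if each panel contains finitely many chambers. We use two standard facts~\cite[Chapter~5]{AB}.
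\begin{enumerate}[\bf i)]
\item Let $d_W(c,c')=x$ and $d_W(c',c'')=z$. Then $|d_W(c,c'')|\leq|x|+|z|$. Equality holds exactly when $xz$ is reduced, and then $d_W(c,c'')=xz$.
\item If $d_W(c,c'')$ is a reduced product $xz$, there is a unique chamber $c'$ with $d_W(c,c')=x$ and $d_W(c',c'')=z$.
\end{enumerate}

\begin{theorem}
\label{T:Buildings}
Let $G$ act on a locally finite building of finite rank, preserving types and transitively on chambers. If the stabilizer of a chamber has a finite convergent presentation, then so does $G$.
\end{theorem}

\begin{proof}
Let $o$ be this chamber and $H$ its stabilizer. The set $N=\{c\neq o\mid d_W(o,c)\in F\}$ is finite and $H$-invariant. For $t\neq o$ and $z=d_W(o,t)$, let $T(t)$ be the chamber such that
\[
d_W(o,T(t))=\pi(z),\qquad d_W(T(t),t)=\pi(z)^{-1}z .
\]
Condition \textbf{(H1)} is clear, and \textbf{(H2)} holds with $\nu(t)=|d_W(o,t)|$. For \textbf{(H3)}, set $x=d_W(o,ao)$. If $T(aT(t))=ao$, then $x\pi(z)$ is reduced and $\pi(x\pi(z))=x$. By Lemma~\ref{L:Shadow}, $xz$ is reduced and $\pi(xz)=x$. Hence $d_W(o,at)=xz\neq1$ and $T(at)=ao$. So $T$ is a head map.

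It remains to prove that $P_T$ is terminating. Associate with a word the sequence of positive integers $\nu(ao)$, where $a$ runs through its letters in $A$. The rules of $\Rr_H$ and the rules $ba\to\nf(ba)$ preserve this sequence. A rule $aa'\to\nf(aa')$ does not increase its sum. If it preserves the sum, then $d_W(o,ao)$ is a prefix of $d_W(o,aa'o)$ that lies in $F$. By~\eqref{E:NormalPair} it is not the greatest one, so the sequence increases lexicographically. Only finitely many sequences of positive integers have a given sum. Hence any sequence of steps uses these rules finitely many times.

After their last use, the words have the form $u_0a_1u_1\cdots a_nu_n$, with $n$ fixed and $u_j\in B^*$. At each step, the first $u_j$ that is affected undergoes an $\Rr_H$-step or loses its last letter. The union of these two relations on $B^*$ is well-founded, by the lifting argument of Lemma~\ref{L:Marked}. So $(u_0,\dots,u_n)$ decreases in a well-founded lexicographic order. Proposition~\ref{P:Criterion} concludes the proof.
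\end{proof}

\section{Finite convergence from geometry}
\label{S:Applications}

We apply the extension theorems to lattices in products, to quasi-isometry classes and to $S$-arithmetic groups. An action is \emph{geometric} if it is isometric, proper and cocompact.

\subsection{Lattices and graphs of groups}

\begin{corollary}
\label{C:Geometric}
A group acting geometrically on a finite product of connected locally finite hyperbolic graphs has a finite convergent presentation whose left-hand sides have length two. This applies in particular to every hyperbolic group.
\end{corollary}

\begin{proof}
The stabilizer $H$ is finite. Present it by its multiplication table on $B=H\setminus\{1\}$, and take the presentation $P_T$ of Theorem~\ref{T:Products}. For a hyperbolic group, use the action on a Cayley graph.
\end{proof}

\begin{corollary}
Let $G$ be the fundamental group of a finite graph of groups in which every edge group has finite index in the adjacent vertex groups. If one vertex group has a finite convergent presentation, then so does $G$.
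\end{corollary}

\begin{proof}
The Bass--Serre tree is locally finite, so Theorem~\ref{T:Products} applies.
\end{proof}

\subsection{Quasi-isometry classes of products}

\subsubsection{Discretisation}
We use the following theorem of Margolis~\cite{Margolis}. Let $G$ be a finitely generated group quasi-isometric to a product of non-elementary hyperbolic groups $\Gamma_1,\dots,\Gamma_m$. Then $G$ acts geometrically on a product $Z_1\times\dots\times Z_m$, preserving the product structure. Here $Z_j$ is quasi-isometric to $\Gamma_j$, and is either a rank one symmetric space of non-compact type or a connected locally finite graph. On the graph factors, $G$ acts by graph isomorphisms.

\begin{theorem}
\label{T:QI}
Let $\Gamma_1,\dots,\Gamma_m$ be non-elementary hyperbolic groups, at most one of which is quasi-isometric to a rank one symmetric space. Then every finitely generated group quasi-isometric to $\Gamma_1\times\dots\times\Gamma_m$ has a finite convergent presentation.
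\end{theorem}

\begin{proof}
Such a group $G$ acts geometrically on $Z\times X$, where $X$ is the product of the graph factors and $Z$ is a point or a rank one symmetric space. The graph factors are hyperbolic, and $X$ has finitely many orbits of vertices.

Let $H$ be the stabilizer of a vertex $o$ of $X$. It acts properly on $Z$. It also acts cocompactly, because a compact set meets only finitely many translates of $Z\times\{o\}$. So $H$ is hyperbolic, possibly finite. By Corollary~\ref{C:Geometric} it has a finite convergent presentation, and Theorem~\ref{T:Products} applies.
\end{proof}

\subsubsection{The remaining case}
Without the restriction on the $\Gamma_j$, the stabilizer $H$ acts geometrically on a product of rank one symmetric spaces. Up to a finite normal subgroup and finite index, it is a product of irreducible cocompact lattices. By~\cite{GS} and Theorem~\ref{T:Products}, the restriction can therefore be removed exactly when all irreducible cocompact lattices in products of two or more rank one Lie groups have finite convergent presentations. We do not know whether they do, even for $\mathrm{PSL}_2(\mathbb R)\times\mathrm{PSL}_2(\mathbb R)$.

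\subsection{\texorpdfstring{$S$}{S}-arithmetic groups}

In this subsection $S$ is a finite set of places of a number field, containing the archimedean ones.

\begin{theorem}
\label{T:Arithmetic}
Let $\GG$ be a simply connected, absolutely almost simple, anisotropic group over a number field $K$, such that $\GG(K\otimes_{\mathbb Q}\mathbb R)$ has real rank one. Then every $S$-arithmetic subgroup of $\GG(K)$ has a finite convergent presentation.
\end{theorem}

\begin{proof}
Let $\Gamma$ be such a subgroup. Let $G_f$ be the product of the groups $\GG(K_v)$ over the finite places $v\in S$ at which $\GG$ is isotropic. The product of their Bruhat--Tits buildings is a locally finite building of finite rank. Since $\GG$ is simply connected, $G_f$ acts on it preserving types and transitively on chambers, with compact open stabilizers~\cite{Tits}.

The group $\GG(K\otimes_{\mathbb Q}\mathbb R)$ is not compact. By strong approximation, the group of $S$-integral points is therefore dense in $G_f$. By the Kneser--Tits property over local fields, $G_f$ is generated by unipotent one-parameter subgroups. See~\cite[Chapter~7]{PR} for both results. These subgroups are divisible, so $G_f$ has no proper subgroup of finite index. The closure of $\Gamma$ has finite index in $G_f$, and hence equals $G_f$. It follows that $\Gamma$ is transitive on chambers.

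The groups $\GG(K_v)$ are compact at the remaining finite places of $S$. So the stabilizer of a chamber in $\Gamma$ is an arithmetic subgroup of $\GG(K)$. As $\GG$ is anisotropic, it is a cocompact lattice in $\GG(K\otimes_{\mathbb Q}\mathbb R)$~\cite[Chapter~4]{PR}. It thus acts geometrically on a rank one symmetric space, and is hyperbolic. We conclude by Corollary~\ref{C:Geometric} and Theorem~\ref{T:Buildings}.
\end{proof}

\end{document}
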